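# Incidences Between Lines and Their Joints in All Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine, up to constant factors, how many incidences $n$ lines in $d$-space can have with their joints. Elekes, Kaplan and Sharir did this for $\mathbb R^3$. We show: (i) In $\mathbb R^d$, for every $d\ge4$, the maximum is $\Theta(n^{4/3})$. (ii) If $k(x)$ lines pass through the joint $x$, then $\sum_x k(x)^{3/(d-1)}=O(n^{d/(d-1)})$ for every $d\ge3$, and the exponent $3/(d-1)$ is best possible. This confirms one prediction of Carbery and Iliopoulou and corrects another. (iii) We find the maximum number of joints with any prescribed pattern of multiplicities. The proofs work over every field, with additional terms in characteristic $p$, which in (i) and (ii) are tight for $n\le p^2$. The main tool is an algebraic substitute for polynomial partitioning. It also extends the Guth–Katz incidence theorem to all fields, for $n\le p^2$.

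## 1 Background

Let $L$ be a set of $n$ lines in $\mathbb F^d$, where $\mathbb F$ is a field and $d\ge3$. A *joint* of $L$ is a point that lies on $d$ lines of $L$ with linearly independent directions. We write $J_L$ for the set of joints, $k(x)$ for the number of lines of $L$ through $x$, and $I(P,L)$ for the number of incidences between a point set $P$ and $L$. The characteristic of $\mathbb F$ is $p$, with $p=\infty$ in characteristic zero. The constants implied by $O(\cdot)$, $\Theta(\cdot)$ and $\lesssim$ depend only on $d$.

Guth and Katz [6] proved that $|J_L|=O(n^{3/2})$ in $\mathbb R^3$. Elekes, Kaplan and Sharir [5] then showed that $m\ge n$ joints in $\mathbb R^3$ have $O(m^{1/3}n)$ incidences with $L$, and that this is tight. For $m\le n$ the Szemerédi–Trotter bound [15] is already tight. The bound on $|J_L|$ was soon extended to $O(n^{d/(d-1)})$ in $\mathbb R^d$ [9, 14], by a proof that, as noted in [9], does not count incidences.

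Much more is now known in three dimensions. Guth and Katz [7] obtained a sharp bound for arbitrary points in $\mathbb R^3$, in terms of the largest number of coplanar lines. Kollár [11] proved weaker bounds over other fields. Carbery and Iliopoulou [2] strengthened the bound of [5] to $\sum_{x\in J_L}k(x)^{3/2}=O(n^{3/2})$ in $\mathbb R^3$. They expected this to hold in every field of characteristic zero, and also in $\mathbb R^d$ with both exponents replaced by $d/(d-1)$.

In higher dimensions, Zhang [17] proved Carbery's conjecture on joints with multiplicities. Iliopoulou [8] bounded the number of $k$-rich joints in $\mathbb R^d$ at which *every* $d$ lines are independent. Walsh [16] bounded incidences in terms of the concentration of the lines on subvarieties, with stronger exponents over $\mathbb R$ than over general fields. Zhang's theorem and the Szemerédi–Trotter theorem together give $I(J_L,L)=O(n^{10/7})$ in $\mathbb R^4$, and we know of no better published bound. Very recently, Lewko [12] and, independently for prime fields, Miao and Xie [13] extended the planar Szemerédi–Trotter theorem to positive characteristic.

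We obtain the following results.

(i) For $m\ge n$, any $m$ joints have $O(n^{4/3}+n^2/p)$ incidences with $L$ if $d\ge4$, and $O(m^{1/3}n+n^2/p)$ incidences if $d=3$ (Theorem 10). These bounds are tight for $n\le p^2$, and in particular in characteristic zero.

(ii) For $n\le p^{3/2}$ we have $\sum_{x\in J_L}k(x)^{3/(d-1)}=O(n^{d/(d-1)})$ (Theorem 11). The case $d=3$ confirms the first expectation of [2]. The second is false for every $d\ge4$, and $3/(d-1)$ is the correct exponent.

(iii) We bound the number of joints at which every $(j-1)$-flat omits at least $k_j$ lines, for $j=2,\dots,d$ (Theorem 8). In characteristic zero this gives the exact order of magnitude for all values of the $k_j$ (Corollary 9).

We also prove the incidence theorem of [7] over every field, for $n\le p^2$ (Theorem 12).

The key step is Theorem 6. Roughly, it says that if each of $m$ points lies on $k$ lines, and each line contains $T$ of the points, then most of the points together impose only $O(m/k)$ conditions on polynomials of degree a small multiple of $T$. Hilbert functions were used to study rich lines by Dvir and Gopi [4]. Lifting the configuration, differentiating along the lifts, and converting incidences into orders of vanishing are ideas from the planar proofs in [12, 13]. To use them in higher codimension we need low-degree equations with independent gradients, and we construct these with the Frobenius roots of [1]. Thus even our results over $\mathbb R$ are proved in positive characteristic.

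## 2 Tools from algebraic geometry

Our statements depend only on the affine dependences among finitely many points: the given ones, and two on each line. These dependences survive field extensions. In characteristic zero they also survive a suitable reduction to arbitrarily large characteristic. Indeed, take the ring generated by the coordinates, the inverses of the nonzero minors that witness independence, and $1/N!$. Its quotient by a maximal ideal is a finite field of characteristic greater than $N$.

We therefore prove all upper bounds over an algebraically closed field $K$ of characteristic $p<\infty$. Characteristic zero follows by letting $p\to\infty$. A generic projection to $K^j$, $j\ge2$, keeps points and lines distinct, preserves incidences, and maps joints to joints.

We quote two theorems. By Lewko [12, Theorem 1], $m$ points and $n$ lines in the plane, and hence in any dimension, have
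$$O\big(m^{2/3}n^{2/3}+m+n+mn/p\big)\tag{1}$$
incidences. By Zhang [17], $\sum_xN(x)^{1/(d-1)}=O(n^{d/(d-1)})$ over any field, where $N(x)$ counts the ordered $d$-tuples of independent lines through $x$. Any two lines through a joint extend to such a tuple, so $N(x)\ge k(x)^2/2$. Hence
$$\sum_{x\in J_L}k(x)^{2/(d-1)}\lesssim n^{d/(d-1)},\qquad I(J_L,L)\lesssim n^{3/2},\tag{2}$$
where the second bound follows from the first by projecting to $K^3$.

**Multiplicities.** Write $\mu_x(f)$ and $\mu_\ell(f)$ for the orders of vanishing of a polynomial $f$ at a point $x$ and along a line $\ell$. The following argument appears in [17, 2].

**Proposition 1.** *If $f\neq0$, then $\sum_{x\in J_L}\mu_x(f)\le n\deg f$.*

**Proof.** Take coordinates in which $\ell$ is the $z_1$-axis, and write $f=\sum_\beta f_\beta(z_1)z'^\beta$. Choose $f_\beta\ne0$ with $|\beta|=\mu_\ell(f)$. For $x\in\ell$ we have $0\le\mu_x(f)-\mu_\ell(f)\le\operatorname{ord}_xf_\beta$, so these differences sum to at most $\deg f$ along $\ell$.

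At a joint $x$, use independent lines $\ell_1,\dots,\ell_d$ as axes, and take a monomial $z^\alpha$ of $f$ with $|\alpha|=\mu_x(f)$. Then $\mu_{\ell_i}(f)\le|\alpha|-\alpha_i$, so $\sum_i(\mu_x(f)-\mu_{\ell_i}(f))\ge\mu_x(f)$. Now sum over the joints. □

**Hilbert functions and thin sets.** For $Y\subseteq K^d$, let $H_Y(E)$ be the dimension of the space of restrictions to $Y$ of polynomials of degree at most $E$. The next estimates are of a standard kind; compare [3].

**Proposition 2.** *Let $Y$ be an algebraic set whose components all have dimension at least $a$, and let $0\le e\le E$ be integers.*

*(i) If $a\ge1$, every nonempty Zariski open set of hyperplanes contains an $h$ with $H_Y(e)\le(e+1)H_{Y\cap h}(e)$.*

*(ii) $H_Y(e)/(e+1)^a\lesssim H_Y(E)/(E+1)^a$.*

**Proof.** (i) Take general hyperplanes $h_0,\dots,h_e$ in the open set, and let $V$ be a component of $Y$. By Bertini's theorem, the reduced sections $V\cap h_i$ have pure dimension $\dim V-1$ and degree $\deg V$, and no two share a component. By Bézout's theorem, a polynomial of degree at most $e$ that vanishes on all of them vanishes on $V$. Hence $H_Y(e)\le\sum_iH_{Y\cap h_i}(e)$.

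(ii) We use induction on $a$. By monotonicity we may assume $a\ge1$ and $E>2e$. Choose $h$ as in (i), containing no component of $Y$. The components of $Y'=Y\cap h$ have dimension at least $a-1$. Multiplication by the equation of $h$ is injective on polynomial functions on $Y$, so $H_Y(i)-H_Y(i-1)\ge H_{Y'}(i)$. Summing over $E/2\le i\le E$ gives
$$H_Y(E)\gtrsim(E+1)\Big(\frac{E+1}{e+1}\Big)^{a-1}H_{Y'}(e)\ge\Big(\frac{E+1}{e+1}\Big)^{a}H_Y(e).\qquad\square$$

For $a<d$, call a finite set $X$ *$(a,E)$-thin* if it lies in the common zero set of some polynomials of degree at most $E$, and every component of that zero set which meets $X$ has dimension at most $a$. If $E<1$, only the empty set is thin.

**Proposition 3.** *There is a constant $c_0>0$ with the following property. Let $E_1\ge\dots\ge E_d>0$, and let $X$ be a finite set with $H_X(E_1)\le c_0E_1\cdots E_d$. Then $X=X_1\cup\dots\cup X_d$, where $X_j$ is $(j-1,E_j)$-thin.*

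**Proof.** Put $e_j=\lfloor E_j\rfloor$ and $Y_0=X$. Let $Z_j$ be the common zero set of all polynomials of degree at most $e_j$ that vanish on $Y_{j-1}$. Let $Y_j$ be the union of the components of $Z_j$ of dimension at least $j$. Then $H_{Y_j}(e_j)\le H_{Y_{j-1}}(e_j)$, so by Proposition 2(ii),
$$H_{Y_j}(e_{j+1})\lesssim\Big(\frac{e_{j+1}+1}{e_j+1}\Big)^{j}H_{Y_{j-1}}(e_j).$$
Multiplying these inequalities gives $H_{Y_{d-1}}(e_d)\lesssim c_0(e_d+1)^d$. For small $c_0$ this is less than $\binom{e_d+d}{d}$, so $Z_d\ne K^d$ and $Y_d=\emptyset$. Put $x\in X$ into $X_j$ for the least $j$ with $x\notin Y_j$. □

**Equations with independent gradients.** Let $R=K[y_1,\dots,y_N]$, with the variables divided into two groups, the second possibly empty. A polynomial has *bidegree $(D,e)$* if its degree is at most $D$ in the first group and at most $e$ in the second. We write $O(D,e)$ for $(O(D),O(e))$, and we only use $N\le2d+1$.

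If $q$ is a power of $p$, every $f\in R$ has a unique expansion
$$f=\sum_{\alpha\in\{0,\dots,q-1\}^N}f_\alpha^{\,q}\,y^\alpha .$$
The degrees of each $f_\alpha$ are at most $1/q$ times those of $f$, and $(g^qf)_\alpha=gf_\alpha$. Let $\mathfrak a^{[q]}$ be the ideal generated by the $q$-th powers of the elements of an ideal $\mathfrak a$. Then $f\in\mathfrak a^{[q]}$ if and only if every $f_\alpha$ lies in $\mathfrak a$; see [1]. The next proof alternates between taking roots and taking Jacobians, in the manner of Kohn's algorithm [10].

**Proposition 4.** *Let $\mathcal C$ be a nonempty finite family of flats in $K^N$, and let $S$ be a set of polynomials of bidegree $(D,e)$ that vanish on all of them. Suppose that every component of the zero set $Z(S)$ that contains a flat of $\mathcal C$ has codimension at least $r\ge1$. Then there are $g_1,\dots,g_r$ of bidegree $O(D,e)$ that vanish on all the flats, and whose gradients are independent at some point of one of them.*

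**Proof.** We use downward induction on $r$. For $r>N$ the hypothesis cannot hold.

Fix $q$ so large that $\mathfrak p^qR_{\mathfrak p}\subseteq SR_{\mathfrak p}$ for the prime ideal $\mathfrak p$ of each component of $Z(S)$. Let $S_i$ be the set of all $f_\alpha$, where $f$ is a product of $i$ members of $S$. If $\mathfrak m$ is the ideal of a point of $Z(S)$, a product of $Nq$ members lies in $\mathfrak m^{Nq}\subseteq\mathfrak m^{[q]}$. Hence $S_{Nq}$ vanishes on $Z(S)$.

Since $1\in S_0$, there is a least $i$, with $1\le i\le Nq$, such that $S_i$ vanishes on all the flats. Choose $h\in S_{i-1}$ that does not, and let $\mathcal C'\neq\emptyset$ consist of the flats on which $h\not\equiv0$. Both $h$ and the members of $S_i$ have bidegree $(ND,Ne)$.

*Claim.* Let $V$ be a component of $Z(S)$ of codimension $r$, on which $S_i$ vanishes and $h\not\equiv0$. Then some $r\times r$ minor of the Jacobian matrix of $S_i$ is not identically zero on $V$.

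Let $\mathfrak p$ be the ideal of $V$. By the Jacobian criterion, it suffices to show that $S_i$ generates $\mathfrak pR_{\mathfrak p}$. Suppose it does not. By Nakayama's lemma, $R_{\mathfrak p}$ has a regular system of parameters $t_1,\dots,t_r$ with $S_i\subseteq(t_1,\dots,t_{r-1},t_r^2)$. So every product of $i$ members of $S$ lies in $(t_1^q,\dots,t_{r-1}^q,t_r^{2q})$.

Let $f$ be a product of $i-1$ members of $S$. Since $t_r^q\in SR_{\mathfrak p}$, the element $t_r^qf$ lies in this last ideal. The $t_j$ form a regular sequence, so $f\in(t_1^q,\dots,t_r^q)$. Thus $s^qf\in\mathfrak p^{[q]}$ for some $s\in R\setminus\mathfrak p$. Then $sf_\alpha\in\mathfrak p$, and so $f_\alpha\in\mathfrak p$, for every $\alpha$. In particular $h\in\mathfrak p$. This contradiction proves the claim.

If some $r\times r$ minor of the Jacobian matrix of $S_i$ is not identically zero on some flat of $\mathcal C$, we are done. Otherwise let $S'$ consist of $S$, $S_i$ and all these minors. By the claim, every component of $Z(S')$ that contains a flat of $\mathcal C'$ has codimension at least $r+1$. Induction gives polynomials $g_j$ as required for $\mathcal C'$. The products $hg_j$ vanish on all flats of $\mathcal C$, and $\nabla(hg_j)=h\nabla g_j$ on those of $\mathcal C'$. So these products work for $\mathcal C$. □

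**Flat points.** Part (ii) below adapts the analysis of flat points in [6, 5] to surfaces of any codimension.

**Proposition 5.** *Let $X$ be $(a,E)$-thin, and let $L$ be a set of at most $n$ lines.*

*(i) There are $a$-flats $\Lambda_x\ni x$, for $x\in X$, such that only $O(nE)$ incidences $(x,\ell)$ have $\ell\not\subseteq\Lambda_x$.*

*(ii) Suppose that $a=2$ and $p>C_1E$, for a suitable constant $C_1$. Then there are pairwise disjoint sets $X_\pi\subseteq X$ and pairwise disjoint sets $L_\pi\subseteq L$, indexed by planes $\pi$ and contained in them, such that*
$$I(X,L)\le\sum_\pi I(X_\pi,L_\pi)+2|X|+O(nE).$$

**Proof.** Apply Proposition 4 to the points of $X$, put the point that it provides last, and repeat with the remaining points. This orders $X$ as $x_1,x_2,\dots$. For each $i$ it gives a system $g^{(i)}$ of $d-a$ polynomials of degree at most $e=O(E)$, which vanish at $x_1,\dots,x_i$ and have independent gradients at $x_i$. Let $\Lambda_{x_i}$ be the tangent flat of $Z(g^{(i)})$ at $x_i$.

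Call an incidence $(x_i,\ell)$ *late* if $\ell$ contains more than $e$ of the points $x_1,\dots,x_i$. In that case $g^{(j)}$ vanishes on $\ell$ for all $j\ge i$, and in particular $\ell\subseteq\Lambda_{x_i}$. At most $e$ incidences on each line are not late. This proves (i).

For (ii), call a point *flat* if it has at least three late incidences. The other points have at most $2|X|$ late incidences in total. Fix a line $\ell$ with direction $v$ and parameter $s$. Let $x_j$ be its last point in the ordering, and write $g^{(j)}=(g_1,\dots,g_{d-2})$. The restriction $\omega(s)$ of $\nabla g_1\wedge\dots\wedge\nabla g_{d-2}$ to $\ell$ has polynomial coordinates of degree at most $de$. It is nonzero at $x_j$, so it has at most $de$ zeros.

Let $(x,\ell)$ be a late incidence, with $x$ flat and $\omega\ne0$ at $x$. Each $g_i$ vanishes on three lines through $x$ in $\Lambda_x$. So $\Lambda_x$ is the tangent plane of $Z(g^{(j)})$ at $x$, and $g_i|_{\Lambda_x}$ has no terms of degree at most $2$ at $x$. Hence $\partial_v\nabla g_i(x)$ annihilates the directions of $\Lambda_x$, and so lies in the span of the gradients at $x$. It follows that $\omega'$ is proportional to $\omega$ at $x$.

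If $\ell$ has at most $2de$ such incidences, discard them. Otherwise all the polynomials $\omega_\alpha\omega_\beta'-\omega_\alpha'\omega_\beta$ vanish identically. Since $de<p$, the ratios of the coordinates of $\omega$ are then constant. So all these points $x$ have the same plane $\Lambda_x$, which we call $\pi(\ell)$. Finally, let $X_\pi$ consist of the flat points with $\Lambda_x=\pi$, and let $L_\pi$ consist of the lines with $\pi(\ell)=\pi$. □

## 3 A substitute for polynomial partitioning

In the next theorem, $Q$ plays the part of the points on a partitioning surface, and $P\setminus Q$ that of the points in the cells.

**Theorem 6.** *There is a constant $C_2$ with the following property. Let $P$ be a set of $m$ points in $K^d$, and let $D,e\ge1$ be integers with $p>C_2e$. Then there is a set $Q\subseteq P$ such that, for every set $L$ of $n$ lines,*
$$H_Q(D)\le C_2\,\frac{mD}{e}\qquad\text{and}\qquad I(P\setminus Q,L)\le C_2\Big(nD+\frac{me}{D}\Big).$$

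**Proof.** **Lifting.** We work in $K^{2d+1}$, with coordinates $(z,u,b)$, where $z,u\in K^d$ and $b\in K$. The first group of variables is $z$ and the second is $(u,b)$. For $X\subseteq K^d$ put
$$\widehat X=\{(z,u,u\cdot z):z\in X,\ u\in K^d\}.$$
A single point $x$ lifts to a $d$-flat $\widehat x$. The commuting derivations $\partial_i=\partial/\partial u_i+z_i\,\partial/\partial b$ are tangent to all these flats.

Let $U$ be the space of polynomials of bidegree $(D,e)$ that vanish on $\widehat P$. The points $z$ such that all of $U$ vanishes on $\widehat z$ form an algebraic set. Let $Y$ be the union of its components of positive dimension, and put $Q=P\cap Y$.

**The Hilbert function of $Q$.** Let $H$ be the largest integer such that some monomials $w_1(z),\dots,w_H(z)$ of degree at most $D$ are independent on $Y\cap h$ for a Zariski dense set of hyperplanes $h$. Then $H_{Y\cap h}(D)\le H$ for general $h$. By Proposition 2(i), $H_Q(D)\le(D+1)H$.

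Suppose that $\sum_iw_i(z)f_i(u,b)$ vanishes on $\widehat Y$. Restricting to the sections $Y\cap\{u\cdot z=b\}$ shows that every $f_i$ vanishes on a dense set, and so is zero. Thus the polynomials of bidegree $(D,e)$ restrict to a space of dimension at least $H\binom{e+d+1}{d+1}$ on $\widehat Y$.

On the other hand, $U$ vanishes on $\widehat Y$ and has codimension at most $m\binom{e+d}{d}$. So $H\le(d+1)m/e$, which gives the first bound.

**Cutting down to one flat.** Let $S$ be a nonempty subset of $P\setminus Q$. We claim that for each $r\le d+1$ there are $g_1,\dots,g_r$ of bidegree $O(D,e)$ that vanish on $\widehat S$ and have independent gradients at some point of $\widehat S$. For $r=0$ there is nothing to prove. Suppose the claim holds for some $r\le d$.

Let $M$ be an $r\times r$ Jacobian minor of the $g_j$ that is not identically zero on $\widehat S$ (with $M=1$ if $r=0$). Put $S'=\{x\in S:M\not\equiv0\text{ on }\widehat x\}$. For $x\in S'$, exactly one component $\Sigma$ of $Z(g_1,\dots,g_r)$ contains $\widehat x$. It has codimension $r$, and the $g_j$ generate its ideal at its generic point.

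Let $G$ consist of $U$, the $g_j$, the $\partial_ig_j$, and $b-u\cdot z$. These polynomials have bidegree $O(D,e)$ and vanish on $\widehat S$. We show that they do not all vanish on $\Sigma$.

Suppose they do. Then each $\partial_i$ preserves the ideal of $\Sigma$, so all iterated derivatives $\partial^\alpha g_j$ vanish on $\Sigma$. The polynomial $w\mapsto g_j(z,u+w,b+w\cdot z)$ has degree $O(e)$, which is less than $p$. By Taylor's formula it vanishes identically for each $(z,u,b)\in\Sigma$. Also $b=u\cdot z$ on $\Sigma$.

Let $V$ be the closure of the projection of $\Sigma$ to $z$-space. We have shown that $\Sigma\subseteq\widehat V\subseteq Z(g_1,\dots,g_r)$. Since $\widehat V$ is irreducible, $\Sigma=\widehat V$, and so $\dim V=d+1-r\ge1$. As $U$ vanishes on $\widehat V$, we get $x\in V\subseteq Y$. This contradicts $x\notin Q$.

Consequently, every component of $Z(G)$ that contains some $\widehat x$ with $x\in S'$ has codimension at least $r+1$. Apply Proposition 4 to these flats, and multiply the resulting $r+1$ polynomials by $M$. The products vanish on all of $\widehat S$, and the claim follows.

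**The Jacobian.** Take $r=d+1$. We obtain polynomials $g_j$ of bidegree $(D',e')=O(D,e)$, and a point $x\in S$, such that the gradients are independent somewhere on $\widehat x$.

Put $G_j(z,u)=g_j(z,u,u\cdot z)$. Restriction to the smooth hypersurface $b=u\cdot z$ lowers the rank of the differentials by at most one, and $G_j(x,u)\equiv0$. Hence, after renumbering,
$$W(u)=\det\big(\nabla_zG_1(x,u),\dots,\nabla_zG_d(x,u)\big)$$
is a nonzero polynomial. Its degree is at most $de'$.

Let $\ell$ be a line through $x$ with direction $v$. Complete $\sigma=u\cdot v$ to linear coordinates $(\sigma,u')$ on $u$-space, and expand
$$G_j(x+sv,u)=g_j(x+sv,\,u,\,u\cdot x+s\sigma)=\sum_i\sigma^ic_i(s,u').$$
In the last argument of $g_j$, each factor $s$ comes with a factor $\sigma$, so $\deg_sc_i\le D'+i$. The whole expression vanishes identically in $u$ for $|S\cap\ell|$ values of $s$. Therefore $c_i=0$ for all $i<|S\cap\ell|-D'$.

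Put $i_\ell=\max\{0,|S\cap\ell|-D'\}$. Differentiating at $s=0$, we see that $\sigma^{i_\ell}$ divides $v\cdot\nabla_zG_j(x,u)$ for every $j$. Hence it divides $W$. Distinct lines through $x$ give non-proportional linear forms $\sigma$, so
$$\sum_{\ell\ni x}i_\ell\le de'.$$

**Peeling.** We may assume $D'\ge D$. We have shown that every nonempty $S\subseteq P\setminus Q$ has a point that lies on only $O(e/D)$ lines with at least $2D'$ points of $S$. Remove such points one at a time, starting from $S=P\setminus Q$. This accounts for $O(me/D)$ incidences. Any other incidence involves one of the last $2D'$ points to be removed from its line, and there are $O(nD)$ of those. □

We will use the theorem in the following form.

**Lemma 7.** *There is a constant $\varepsilon>0$ with the following property. Let $P$ be a set of $m$ points, each on at least $k\ge1$ of $n$ given lines. Put $T=mk/n$ and $\lambda=\min\{k,p/T\}$, and suppose that $T\ge1/\varepsilon$. Let $k=w_1\ge\dots\ge w_d>0$ and $0<\delta\le\varepsilon$. Then either*
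$$m^{d-1}\lambda\,w_1\cdots w_d\lesssim\delta^{-d}n^d,\tag{3}$$
*or, for some $j$, the set $P$ has a $(j-1,\delta mw_j/n)$-thin subset with at least $m/(2d)$ points.*

**Proof.** We first find $Q\subseteq P$ with $|Q|\ge m/2$ and $H_Q(\varepsilon T)\lesssim m/\lambda$. If $\varepsilon\lambda<1$, take $Q=P$.

Otherwise apply Theorem 6 with $D=\lfloor\varepsilon T\rfloor$ and $e=\lfloor\varepsilon^2\lambda T\rfloor$. For small $\varepsilon$ this is allowed, because $p\ge\lambda T\ge e/\varepsilon^2$. It gives $H_Q(D)\lesssim m/\lambda$, and
$$k\,|P\setminus Q|\le C_2(\varepsilon mk+2\varepsilon\lambda m)\le mk/2 .$$

Now put $E_j=\delta mw_j/n$, so that $E_1\le\varepsilon T$. If $H_Q(E_1)>c_0E_1\cdots E_d$, we get (3). Otherwise Proposition 3 splits $Q$ into $d$ thin sets, and we take the largest. □

Let $k_2\ge\dots\ge k_d\ge1$ be integers. Say that a point $x$ has *type* $(k_2,\dots,k_d)$ if, for each $j$ and each $(j-1)$-flat through $x$, at least $k_j$ lines of $L$ pass through $x$ and are not contained in that flat. Every such point is a joint.

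**Theorem 8.** *For any $n$ lines in $\mathbb F^d$, the number of points of type $(k_2,\dots,k_d)$ is*
$$O\left(\Big(\frac{n^d}{k_2^3\,k_3\cdots k_d}\Big)^{1/(d-1)}+\frac n{k_2}+\Big(\frac{n^{d-1}}{p\,k_2k_3\cdots k_d}\Big)^{1/(d-2)}\right).$$

**Proof.** Let $m$ be the number of these points, and put $k=k_1=k_2$. We may assume that $mk/n\ge1/\varepsilon$. Apply Lemma 7 with $w_j=k_j$. In the second alternative, Proposition 5(i) gives $k_jm/(2d)\lesssim\delta mk_j$, which is false if $\delta$ is a small enough constant. So (3) holds. The cases $\lambda=k$ and $\lambda=pn/(mk)$ give the first and third terms. □

**Remark.** Zhang's theorem gives the first term with $k_2^2$ in place of $k_2^3$, and the extra factor is the Szemerédi–Trotter gain. The real case with all $k_j$ comparable contains Iliopoulou's theorem [8]. A joint on $k+1$ lines has type $(k,1,\dots,1)$, so in characteristic zero there are $O((n^d/k^3)^{1/(d-1)}+n/k)$ such joints.

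**Corollary 9.** *In characteristic zero, if $n/k_2$ exceeds a suitable constant, the maximum number of points of type $(k_2,\dots,k_d)$ is*
$$\Theta\left(\min_{2\le j\le d}\Big(\frac{n^j}{k_2^3\,k_3\cdots k_j}\Big)^{1/(j-1)}+\frac n{k_2}\right).$$

**Proof.** **Upper bound.** A generic projection to $j$-space produces points of type $(k_2,\dots,k_j)$. Apply Theorem 8 if $j\ge3$, and (1) if $j=2$.

**Lower bound.** Put $k=k_2$. For $n=O(k^2)$, take $\Theta(n/k)$ points, each with its own $k+d$ generic lines.

For larger $n$, fix a real number $t\ge1/k$, and let $j$ be the largest index with $tk_j\ge1$. Write $[y]=\{1,\dots,\lceil y\rceil\}$, and consider the grid
$$P=[tk]\times[tk^2]\times[tk_3]\times\dots\times[tk_j]\times\{0\}^{d-j}.\tag{4}$$
Through each point of $P$ draw the lines with directions in the families
$$\mathcal D_2=\{\mathbf e_1+a\mathbf e_2:0\le a\le k\},\qquad\mathcal D_i=\{\mathbf e_i+a\mathbf e_2:0\le a\le k_i\}\quad(3\le i\le j),$$
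where $a$ is an integer. If $j<d$, also draw $k_{j+1}+d$ generic lines through each point.

For $i\le j$, a subspace of dimension $i-1$ cannot contain two directions from each of $\mathcal D_2,\dots,\mathcal D_i$, since these span $\mathbf e_1,\dots,\mathbf e_i$. So it omits at least $k_i$ of the directions. The generic lines do the same for $i>j$. Hence every point of $P$ has the required type.

Each line with direction $v\in\mathcal D_i$ contains a point $x\in P$ with $x-v\notin P$, and there are $O(|P|/(tk_i))$ such points. Also $k_{j+1}<1/t$ if $j<d$. So we have used $O(|P|/t)$ lines in all. Now $|P|/t=\Theta(n_t)$, where
$$n_t=t^{j-1}k^3k_3\cdots k_j=k^2\prod_{i=2}^d\max\{1,tk_i\}.$$
This increases continuously from $k^2$ to infinity. Choose $t$ so that $n_t$ is a small constant multiple of $n$. Then $|P|=\Theta(tn)$, which is the $j$-th expression in the minimum. □

**Remark.** For $t\ge1$ and $\lceil tk\rceil<p$, the grid (4) can be read modulo $p$. Its second factor then has $\min\{\lceil tk^2\rceil,p\}$ elements, and there are still $O(|P|/t)$ lines. When $tk^2>p$, it attains the third term in Theorem 8.

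## 4 Incidences between lines and joints

**Theorem 10.** *Let $L$ be a set of $n$ lines in $\mathbb F^d$, and let $J$ be a set of at most $m$ of its joints. Then*
$$I(J,L)=\begin{cases}O(m^{2/3}n^{2/3}+n+mn/p)&\text{if }m\le n,\\ O(m^{1/3}n+n^2/p)&\text{if }n\le m\le n^{3/2}\text{ and }d=3,\\ O(n^{4/3}+n^2/p)&\text{if }m\ge n\text{ and }d\ge4.\end{cases}$$
*Over every field, all three bounds are tight in the worst case for $n\le p^2$.*

For $d=3$ and $m>n^{3/2}$, the bound $O(n^{3/2})$ of (2) applies. The case $d\ge4$ will follow from the next theorem. Put
$$\theta=\frac3{d-1},\qquad\kappa=1+\frac{n^{2/3}}p .$$

**Theorem 11.** *For any set $L$ of $n$ lines in $\mathbb F^d$,*
$$\sum_{x\in J_L}k(x)^{\theta}=O\big(\kappa^\theta n^{d/(d-1)}\big).$$
*Over every field, the bound is tight in the worst case for $n\le p^2$.*

**Discussion.** (a) We have $\kappa\le2$ for $n\le p^{3/2}$, and $\kappa=1$ in characteristic zero.

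(b) The construction below gives $\Theta(n)$ joints in $\mathbb R^d$, each on $\Theta(n^{1/3})$ lines. So the bound $O(n^{d/(d-1)})$ fails for every exponent larger than $\theta$. In particular, for $d\ge4$ it fails for the exponent $d/(d-1)$ proposed in [2].

(c) The case $d=3$ of Theorem 10 is essentially the argument of [5], with (1) in place of the Szemerédi–Trotter theorem. The substance lies in the case $d\ge4$.

We will use twice the fact that a plane $\pi$ contains at most $n$ joints. This holds because each of them lies on a line that meets $\pi$ in that point only.

**Proof of Theorem 10.** We assume for now the upper bound of Theorem 11.

**Upper bound.** For $m\le n$ use (1). For $d\ge4$, project to $K^4$ and apply Theorem 11, where now $\theta=1$.

For $d=3$, the set $J$ lies on a surface of degree $E=O(m^{1/3})=O(n^{1/2})$. If $p\le C_1E$, then $n^{3/2}\lesssim n^2/p$, and (2) suffices. Otherwise apply Proposition 5(ii), and put $m_\pi=|X_\pi|\le n$ and $n_\pi=|L_\pi|$. By (1) and Hölder's inequality,
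$$I(J,L)\lesssim nE+m+\sum_\pi\Big(n^{1/3}m_\pi^{1/3}n_\pi^{2/3}+\frac{n\,n_\pi}p\Big)\lesssim m^{1/3}n+\frac{n^2}p .$$

**Lower bound.** Take the grid (4) with $k_3=\dots=k_d=1$ and $t=1$. It has $\Theta(k\min\{k^2,p\})$ points and at most a constant times as many lines. For large $n\le p^2$, a suitable $k=\Theta(\kappa n^{1/3})$ therefore gives at most $n$ lines and $\Theta(n)$ joints, each on at least $k$ lines. This matches Theorem 11, the bound for $d\ge4$, and the term $n^2/p$ for $d=3$.

For $d=3$, the choice $t=\Theta(m/n)$, $k=\Theta((n/t^2)^{1/3})$, $k_3=1$ gives $\Theta(m^{1/3}n)$ incidences. It requires $tk^2\le p$, which can be arranged whenever $m^{1/3}n\ge n^2/p$.

For $m\le n$, the term $n$ is attained by concurrent lines. When the term $m^{2/3}n^{2/3}$ dominates, it is attained by the usual planar grid $[A]\times[2AB]$ with the lines $y=ax+b$, $a\in[B]$, $b\in[AB]$. The term $mn/p$ is attained by random points and lines in $\mathbb F_p^2$. Adding $d$ lines through each point turns the points into joints. □

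**Proof of Theorem 11.** The lower bound has just been proved.

**Small characteristic.** Suppose that $p\le Cn^{1/2}$, for a large constant $C$, so that $n^{1/6}\lesssim\kappa$. If $k(x)\le2n^{1/2}$, then $k(x)^\theta\lesssim\kappa^\theta k(x)^{2/(d-1)}$, and (2) bounds the contribution of these joints. Since two points lie on at most one common line, there are fewer than $n^{1/2}$ other joints, and they have at most $2n$ incidences. They contribute $O(n^{\max\{1,\theta\}})=O(n^{d/(d-1)})$.

From now on we assume $p>Cn^{1/2}$.

**Weighting the lines.** Choose a plane that contains as many lines of $L$ as possible. Give each of these lines a weight $\nu(\ell)$ equal to their number, remove them, and repeat until no lines remain. The successive weights do not increase.

When the weight $\nu(\ell)$ is first used, all lines of weight at most $\nu(\ell)$ are still present. Hence no plane contains more than $\nu(\ell)$ of them. Counting pairs, we find that every coplanar set $L'\subseteq L$ satisfies
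$$|L'|^2\le2\sum_{\ell\in L'}\nu(\ell).\tag{5}$$

Let $\pi_1,\pi_2,\dots$ be the chosen planes, and let $n_1,n_2,\dots$ be the corresponding weights, so that $\sum n_i=n$. Vanishing to order $\lceil n_i^{1/(d-2)}\rceil$ along $\pi_i$ imposes $O(n_i\Delta^2)$ linear conditions on polynomials of degree $\Delta$. So some nonzero polynomial of degree $O(n^{1/(d-2)})$ satisfies all these conditions. Put $\nu(x)=\max_{\ell\ni x}\nu(\ell)$. Proposition 1 gives
$$\sum_{x\in J_L}\nu(x)^{1/(d-2)}\lesssim n^{(d-1)/(d-2)}.\tag{6}$$

**Pruning.** Let $k\le n$ range over the powers of $2$, and put
$$\nu_k=n^{1/(d-1)}(k/\kappa)^{\theta(d-2)},\qquad L_k=\{\ell\in L:\nu(\ell)\le\nu_k\}.$$
A joint with $k\le k(x)<2k$ and $\nu(x)>\nu_k$ satisfies
$$k(x)^\theta\lesssim\kappa^\theta\big(\nu(x)\,n^{-1/(d-1)}\big)^{1/(d-2)}.$$
By (6), all such joints together contribute $O(\kappa^\theta n^{d/(d-1)})$.

Let $P_k$ be the set of remaining joints with $k\le k(x)<2k$, and put $m_k=|P_k|$. All lines through these joints belong to $L_k$. It remains to bound $\sum_kk^\theta m_k$.

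Fix a large constant $A$. The scales with $k<A$ contribute $O(|J_L|)$. Those with $m_k<An/k$ contribute $O(n^\theta+n\log n)$. Both quantities are $O(n^{d/(d-1)})$.

For every other scale, put $T=m_kk/n\ge A$. By (2), $T\lesssim n^{1/2}$. Apply Lemma 7 to $P_k$ and $L$, with $(w_1,\dots,w_d)=(k,k,k,1,\dots,1)$ and a small constant $\delta$.

**Scales at which (3) holds.** We have $1/\lambda\le1/k+T/p\lesssim1/k+\kappa n^{-1/6}$. So (3) gives
$$k^\theta m_k\lesssim n^{d/(d-1)}\big(k^{-1}+\kappa n^{-1/6}\big)^{1/(d-1)}.$$
There are $O(\log n)$ scales, so the sum of these terms is $O(\kappa^\theta n^{d/(d-1)})$.

**Scales with a thin subset.** Suppose that $X\subseteq P_k$ has at least $m_k/(2d)$ points and is $(j-1,\delta m_kw_j/n)$-thin. Every joint lies on a line outside any given proper flat. So if $j\ge4$, Proposition 5(i) gives $|X|\lesssim\delta m_k$, which is false for small $\delta$. Hence $j\le3$, and $X$ is $(2,\delta T)$-thin.

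Since $p>Cn^{1/2}$, Proposition 5(ii) applies to $X$ and $L_k$. Put $m_\pi=|X_\pi|$ and $n_\pi=|L_\pi|$. Both are at most $n$, so $m_\pi n_\pi/p\le\kappa(m_\pi n_\pi)^{2/3}$. By (1) and Hölder's inequality,
$$m_kk\lesssim\kappa\,m_k^{2/3}\Big(\sum_\pi n_\pi^2\Big)^{1/3}+m_k+n+\delta m_kk .$$
For $\delta$ small and $A$ large, the last three terms can be absorbed into the left side. The sets $L_\pi$ are disjoint, so (5) yields
$$m_k\lesssim(\kappa/k)^3\sum_{\ell\in L_k}\nu(\ell).$$
Since $3-\theta=\theta(d-2)$, this says that
$$k^\theta m_k\lesssim\kappa^\theta n^{1/(d-1)}\sum_{\ell:\ \nu(\ell)\le\nu_k}\frac{\nu(\ell)}{\nu_k}.$$
The numbers $\nu_k$ grow geometrically, so each line contributes $O(1)$ to the sum over all scales. The total is $O(\kappa^\theta n^{d/(d-1)})$, as required. □

## 5 Further implications

Theorem 6 also applies to points that are not joints. Over $\mathbb R$, the following is the incidence theorem of Guth and Katz [7].

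**Theorem 12.** *Let $P$ be a set of $m$ points and $L$ a set of $n\le p^2$ lines in $\mathbb F^3$, with at most $s$ lines in any plane. Then*
$$I(P,L)=O\big(m^{1/2}n^{3/4}+m^{2/3}n^{1/3}s^{1/3}+m+n+ms/p\big).$$

**Proof.** By splitting $L$ into $O(1)$ parts, we may assume that $n\le cp^2$ for a small constant $c$. (If $p=O(1)$, the bound is trivial.) We may also assume that every point lies on a line.

If $m\ge n^{3/2}$, put $Q=P$. All the lines, and hence $Q$, lie on a surface of degree $D=O(n^{1/2})$.

If $m<n^{3/2}$, apply Theorem 6 with $D=\lceil m^{1/2}n^{-1/4}\rceil$ and $e=\lceil6C_2n^{1/2}\rceil$. Then $I(P\setminus Q,L)\lesssim m^{1/2}n^{3/4}+n$. Also $H_Q(D)\le D^3/6<\binom{D+3}{3}$, so $Q$ again lies on a surface of degree $D=O(n^{1/2})$.

In both cases $nD\lesssim m^{1/2}n^{3/4}+n$, and Proposition 5(ii) applies to $Q$. Now use (1) in each plane, together with
$$\sum_\pi(m_\pi n_\pi)^{2/3}\le m^{2/3}(ns)^{1/3}\qquad\text{and}\qquad\sum_\pi m_\pi n_\pi\le ms.\qquad\square$$

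**Remarks.** (1) The range $n\le p^2$ in Theorem 12 is optimal up to a constant factor. The $p^3$ points of $\mathbb F_p^3$ have $np$ incidences with $n$ random lines, which violates the bound once $n/p^2$ is large.

(2) For $n>p^2$ the upper bounds of Theorems 10 and 11 remain valid, but we do not claim that they are tight. In that range the true answer depends on the field, and not only on its characteristic.
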